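# FERROMAGNETIC PHASE OF RANDOM-FIELD $Z_n$ MODELS AND RANDOMLY PINNED CHARGE-DENSITY WAVES UP TO THE PURE CRITICAL TEMPERATURE

Claude

*Autonomous unpublished manuscript*

ABSTRACT: We study the $Z_n$ ferromagnet in $d\ge3$ dimensions, with a random field of arbitrary strength, possibly infinite, on a fraction $x$ of the sites. Let $n$ be even, and let $T$ be any temperature below the pure critical temperature at which the pure model has no latent heat. This condition excludes at most countably many temperatures. We prove that for small $x$ there are $n$ ferromagnetic Gibbs states, whose magnetizations approach those of the pure model as $x\to0$. The result also holds for weak random fields on all sites, and for Potts models with any number of states. For the $Z_6$ model on the simple cubic lattice it establishes the ferromagnetic phase seen in simulations, up to at least $T=1.97J$. It also shows that the proposed power-law correlated phase cannot approach $x=0$ at any of the temperatures covered.

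## I. INTRODUCTION

A weak random field destroys the magnetization of a three-dimensional $XY$ model,[1,2] but a crystalline anisotropy is expected to restore it. Fisch[3] simulated a $Z_6$ model with a fraction $x$ of the spins frozen in random directions, which describes a strongly pinned commensurate charge-density wave. At $x=1/16$ he found ferromagnetism only below $T=1.0J$. Above it, up to $1.74J$, he reported an unmagnetized phase with quasi-long-range order (QLRO). This raises the question of how much of the ordered phase of the pure model survives the pinning.

For the random-field Ising model, order at low temperature was proved by Imbrie and by Bricmont and Kupiainen.[4] Ding and Zhuang[5] gave a short proof which includes Potts models, and Chen *et al.*[6] extended it to symmetric systems satisfying a Peierls condition. These arguments use contours around a ground state. A $Z_n$ domain wall costs $J[1-\cos(2\pi/n)]$ per bond, so they require $T\lesssim J/n^2$.

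Ding, Liu and Xia[7] reached every $T<T_c$ for $n=2$. They used the coarse graining of the Ising random-cluster model,[8] together with its spatial mixing. Supercritical estimates of this kind have recently been obtained for real-valued spins.[9] We know of no corresponding random-field theorem for clock or Potts models.

In this work we prove such a theorem, without using any rate of mixing. A contour of the random system is compared with the same contour in the pure system by cutting along a surface around it. The main step is to show that the cut can be made to cost less than the contour.

Several tools are borrowed. We use Gaussian domination,[10] Ginibre's inequalities,[11] Pfister's classification of pure phases,[12] and Chayes's representation of planar spins.[13] The couplings follow ideas from the theory of Bernoulli processes,[14] and the block labels resemble those of the Wulff construction.[15] Rotating the fields along with the spins is the idea of Ref. 5, and the accompanying multiscale estimate goes back to Ref. 16.

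## II. RANDOM FIELD MODEL

At each site of $\mathbb Z^d$ let $\sigma_i\in Z_n$, $\theta_i=2\pi\sigma_i/n$ and $S_i=(\cos\theta_i,\sin\theta_i)$. The Hamiltonian of Ref. 3 is, up to a constant,

$$\mathcal H=-J\sum_{\langle ij\rangle}S_i\cdot S_j-G\sum_{i'}\cos\frac{2\pi}{n}(\sigma_{i'}-h_{i'}).\tag{1}$$

Each site is independently a defect site $i'$ with probability $x$. The $h_{i'}$ are independent and uniform in $Z_n$, and $0\le G\le\infty$.

We treat the more general Boltzmann weight

$$\exp\Big(\beta\sum_{\langle ij\rangle}S_i\cdot S_j\Big)\prod_i p_i(\sigma_i),\qquad \beta=J/T.\tag{2}$$

The $p_i$ are independent, identically distributed probability vectors on $Z_n$, with a law invariant under cyclic shifts. Let $t_i$ be the total variation distance from $p_i$ to the uniform vector, and let $\delta=\mathbb E\,t_i$. For Eq. (1) we have $\delta\le x$ for every $G$. Weak fields on all sites also give small $\delta$.

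We call Eq. (2) the clock model. Letting $S_i$ range instead over the $n$ unit vectors of a regular simplex gives the Potts model. The two coincide for $n=3$.

For the pure model ($\delta=0$), let $\mu^k$ be the infinite-volume state with boundary condition $k$, and let $m_k=\mu^k(S_i)$. The vectors $m_k$ are nonzero and distinct for $\beta>\beta_c=J/T_c$. The pure pressure is convex in $\beta$, so it is differentiable outside a countable set. Write $M$ for the limit of the mean spin over centered cubes.

**Theorem.** *Let $d\ge3$. Consider the clock model with $n$ even, or the Potts model with any $n\ge2$. Let $\beta>\beta_c$ be a point at which the pure pressure is differentiable, and let $\varepsilon>0$. There is $\delta_0>0$ with the following property. If $\delta\le\delta_0$ and $|\beta'-\beta|\le\delta_0$, then for almost every $p$ and every $k\in Z_n$, the model (2) at coupling $\beta'$ has a Gibbs state in which, almost surely, $M$ exists and*

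$$|M-m_k(\beta)|\le\varepsilon .$$

The scales in the proof are chosen in the order $r,\ell,K,L$, and $\delta_0$ is chosen last. Constants $C,c>0$ may depend on $d,n,\beta,\varepsilon$, but not on $\ell,K,L$. Constants $C_d,c_d$ depend only on $d$.

## III. COARSE GRAINING OF THE PURE MODEL

### A. Standard facts

Write $\pi_U$ for the pure measure on a finite set $U$ with free boundary conditions, and $H(\cdot|\cdot)$ for relative entropy. Let $W(\nu,\nu')$ be the least expected number of disagreeing sites in a coupling of $\nu$ and $\nu'$. If $\pi$ is a product of measures on sets of $v$ sites which partition $U$, Marton's inequality[17] states that

$$W(\nu,\pi)\le\sqrt{v|U|H(\nu|\pi)/2}.\tag{3}$$

"Connected" refers to nearest neighbors, and "$*$-connected" to neighbors in the maximum norm. Put $\alpha=d/(d-1)$. We use three geometric facts.[18]

* **(G1)** In $\mathbb Z^d$ or in a cube, a minimal set separating two sites is $*$-connected.
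* **(G2)** If $\Gamma$ is finite and $*$-connected, and $V$ is a component of its complement, then the sites of $V$ which are $*$-adjacent to $\Gamma$ form a connected set.
* **(G3)** In a cube, or a union of two adjacent equal cubes, a set of $v$ sites filling at most half of the region has at least $c_dv^{1/\alpha}$ boundary edges within the region.

By Ginibre's inequalities,[11,12] each $\mu^k$ is a translation-invariant extremal Gibbs state, and so it is mixing. The next lemma is due to Pfister.[12] We include a proof of the form we need.

**Lemma 1.** *Every periodic pure Gibbs state $\nu$ at $\beta$ is a mixture of the $\mu^k$.*

*Proof.* For a finitely supported integer vector $a$, set $u(a)=\mu^0(e^{ia\cdot\theta})$ and $v(a)=\nu(e^{ia\cdot\theta})$. The function $u$ is real and even.

In a finite box take independent copies $\theta$, with boundary condition $0$, and $\theta'$, with a boundary condition drawn from $\nu$. Write $\theta=\phi-\phi'$ and $\theta'=\phi+\phi'$, where $\phi_i,\phi_i'$ are multiples of $\pi/n$ of equal parity. In both models $S_i\cdot S_j$ is a positive combination of terms $\cos k(\theta_i-\theta_j)$, including $k=1$. The joint Boltzmann factor therefore expands as a positive combination of terms $f(\phi)f(\phi')$. Hence $\langle f(\phi)g(\phi')\rangle$ is a positive semidefinite symmetric form.

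Apply the Schwarz inequality to $f=\sin(a\cdot\phi)$ and to the real and imaginary parts of $g=e^{i(a+2b)\cdot\phi'}$. In the infinite-volume limit this gives

$$|u(b)v(a+b)-u(a+b)v(b)|^2\le C\,[u(a)-\operatorname{Re}v(a)].$$

In particular the right side is nonnegative. Differentiability of the pressure forces $\nu$ and $\mu^0$ to have the same energy density. So the right side vanishes when $a$ consists of charges $\pm1$ at the ends of a bond.

All Fourier coefficients of the bond weight are positive. Changing the flow on one bond in the character expansion thus gives $u(a+b)\ge c\,u(b)$ for such $a$. Mixing gives $u(b)>0$ when $b$ consists of widely separated unit charges. Therefore $u>0$ everywhere, and $v(b)/u(b)$ depends only on $\sum_i b_i$ modulo $n$. It follows that $\nu$ is a linear combination of the $\mu^k$. The coefficients are nonnegative because these states are mutually singular. ∎

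Every limit of the torus states is consequently $\bar\mu=n^{-1}\sum_k\mu^k$. Gaussian domination[10] gives

$$\bar\mu\big(e^{\langle f,S\rangle}\big)\le e^{\langle f,\mathcal Gf\rangle/2\beta},\qquad \mathcal G=(-\Delta)^{-1},\tag{4}$$

for every finitely supported vector-valued $f$ with $\sum_if_i=0$.

The *wall* of a cube is its outermost layer of sites. The remaining sites are its *interior*.

**Lemma 2.** *Fix $K$. Let $U_j$ be a finite union of grid cubes of side $L_j\to\infty$, where $K$ divides $L_j$. Suppose that $H(\nu_j|\pi_{U_j})=o(|U_j|)$. View a sample of $\nu_j$ from a uniform point of $U_j\cap K\mathbb Z^d$. Then every limit law is a mixture of the $\mu^k$.*

*Proof.* The limit is periodic. Fix a cube and translate it by the points of $U_j\cap K\mathbb Z^d$. All but a vanishing fraction of the translates lie in $U_j$, and they split into boundedly many families of disjoint cubes.

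For each cube, consider the mean relative entropy of its interior given its wall, with respect to the Gibbs kernel. Under $\pi_{U_j}$, the interiors in one family are independent given all other spins. By the chain rule and convexity, their entropies sum to at most $H(\nu_j|\pi_{U_j})$. The average over translates therefore tends to zero. Thus the limit is a Gibbs state, and Lemma 1 applies. ∎

### B. The effect of a typical boundary condition

For a cube $q$, let $\mu_q^\sigma$ be the law obtained by keeping the wall of $\sigma$ and resampling the interior with the pure Gibbs kernel. Put

$$D_q(\sigma)=W(\mu_q^\sigma,\mu^0|_q).$$

**Lemma 3.** *For every $\gamma>0$ and every $\ell$, there is a multiple $K$ of $\ell$ such that $\mu^0(D_q)\le\gamma K^d$ for cubes $q$ of side $K$.*

*Proof.* Tile the lattice by cubes of side $R$. Let $\lambda_R$ be the product measure in which all walls are set to $0$ and the interiors have their Gibbs laws. We first show that, for every finite union $q$ of tiles,

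$$W(\mu^0|_q,\lambda_R|_q)\le\epsilon_R|q|,\qquad \epsilon_R\to0.\tag{5}$$

*Monotonicity.* For the clock model write $S_i=(X_i\xi_i,Y_i\zeta_i)$, where $X_i\ge0$, $Y_i=\sqrt{1-X_i^2}$, and $\xi_i,\zeta_i=\pm1$. Since $n$ is even, the two signs can be taken a priori fair, independent of each other and of $X_i$. Given $X$, they form independent Ising ferromagnets with couplings $\beta X_iX_j$ and $\beta Y_iY_j$.[13]

Fix the spins outside a finite set $\Lambda$ to $0$. Let $\omega,\omega'$ be the random-cluster configurations[19] of the two Ising models. In $\omega$ the fixed sites are wired together and have sign $+$. In $\omega'$ they are isolated. All other clusters have independent fair signs.

The triple $(X,\omega,-\omega')$ increases stochastically when $\Lambda$ shrinks. To see this, add a term $h\cos\theta_i$ to the exponent at each site to be fixed. By Griffiths' inequalities, the logarithm of the $\xi$ partition function has nonnegative mixed second derivatives in the variables $(X,h)$. The logarithm of the $\zeta$ partition function is likewise supermodular in $Y$, and hence in $X$. Holley's inequality shows that $X$ increases stochastically with $h$. Now let $h\to\infty$, and use the monotonicity of random-cluster measures in their couplings and wiring.

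As $\Lambda\uparrow\mathbb Z^d$, the law $P_\Lambda$ of the triple therefore decreases to a translation-invariant law $P_\infty$.

*The $\omega'$ clusters are finite.* For $n=2$ there are no $\omega'$ bonds. Otherwise, consider the map which sets $Y$ to its maximum at both ends of a bond and opens that bond. It is boundedly many-to-one, and it changes the weight of $(X,\omega')$ by a bounded factor. So $\omega'$ is insertion tolerant, and it has at most one infinite cluster.[20] For $i\ne j$ we then have

$$\mu^0(\sin\theta_i\sin\theta_j)\ge\sin^2(2\pi/n)\,P_\infty(i\text{ and }j\text{ lie in the infinite }\omega'\text{ cluster}).$$

Average over pairs in a large cube. The left side tends to zero by mixing. The averaged probability is asymptotically at least the square of the percolation probability, which must therefore vanish.

*The coupling.* Let $\Lambda$ be a large union of tiles. Couple $P_\Lambda$ monotonically to the system in which the walls are also fixed, and give equal signs to clusters common to both. Fix a radius $\rho$ and a site $i$ far from the walls.

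The marginals of each coordinate near $i$ have the same limit in the two systems. Since the coupling is monotone, the triples agree within distance $\rho+1$ of $i$ with probability tending to one as the distance to the walls grows. If they agree there, the spins at $i$ can differ in only two cases:

1. In the first system, the $\omega'$ cluster of $i$ reaches distance $\rho$.
2. In the first system, the $\omega$ cluster of $i$ reaches distance $\rho$ but is not wired.

Monotonicity gives $P_\Lambda(i\text{ is wired})\ge P_\infty(i\leftrightarrow\infty\text{ in }\omega)$. So, as $\Lambda\uparrow\mathbb Z^d$, each case has probability at most that of a finite cluster reaching distance $\rho$ under $P_\infty$. This tends to zero as $\rho\to\infty$. Most sites are far from the walls when $R$ is large, which proves Eq. (5).

For the Potts model the same coupling works with the single wired random-cluster configuration $\omega$.

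*Conditioning on the wall.* Let $K$ be a multiple of $R\ell$. Couple $\sigma\sim\mu^0|_q$ and $\sigma'\sim\lambda_R|_q$ as in Eq. (5). Let $\lambda^\tau$ be the law of $\sigma'$ given the values $\tau$ of $\sigma$ on the wall of $q$. The mean of $H(\lambda^\tau|\lambda_R|_q)$ is the mutual information of $\sigma'$ and $\tau$, which is at most $2dK^{d-1}\log n$. The triangle inequality and Eq. (3) give

$$K^{-d}\mu^0(D_q)\le2\epsilon_R+\sqrt{dR^d\log n/K}.$$

Choose $R$ large, and then $K$ large. ∎

### C. Cells and blocks

Fix $\eta>0$ smaller than both $\varepsilon/8$ and $\frac14\min_{k\ne k'}|m_k-m_{k'}|$. A *cell* is a grid cube of side $\ell$. It has *label* $k$ if its mean spin is within $\eta$ of $m_k$. It is *correct* if it and all its $*$-neighbors have one common label. We take $\ell$ large enough that a cell has label $k$ with $\mu^k$-probability at least $3/4$.

**Lemma 4.** *There is $r$ such that, for all large multiples $\ell$ of $r$ and every finite set $\mathcal A$ of cells,*

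$$\mu^0(\text{all cells of }\mathcal A\text{ are incorrect})\le y^{|\mathcal A|},\qquad y=e^{-c\ell^{d-2}}.$$

*Proof.* For a grid cube of side $r$, let $\varphi$ be the distance from its mean spin to the set $\{m_k\}$. By ergodicity, $\mu^k(\varphi)\le\eta/4$ for large $r$.

Let $B$ be the cube formed by a cell and its $*$-neighbors. Let $\Pi_B$ be the orthogonal projection onto functions which are supported in $B$, constant on $r$-cubes, and of sum zero. Define two events:

* $E_1(B)$: the average of $\varphi$ over $B$ exceeds $\eta/2$.
* $E_2(B)$: $\|\Pi_BS\|^2>\eta^2\ell^d/16$.

If neither occurs, the mean spin of $B$ is within $3\eta/4$ of some $m_k$, and every cell mean is within $\eta/4$ of the mean of $B$. The central cell is then correct.

We have $\pi_B(E_1)\le e^{-c\ell^d}$ for large $\ell$. Otherwise, conditioning on $E_1$ along a subsequence would cost entropy $o(\ell^d)$, and Lemma 2 would give a mixture of the $\mu^k$ with mean $\varphi$ at least $\eta/2$. A boundary condition changes probabilities by at most a factor $e^{C\ell^{d-1}}$. So $E_1$ occurs in $N$ given disjoint cubes with probability at most $e^{-cN\ell^d}$.

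For $E_2$, let $\Pi$ be the sum of the projections for $N$ disjoint cubes. The Poincaré inequality in each cube gives $\|\Pi\mathcal G\Pi\|\le C_d\ell^2$. The sum of $\mathcal G(i,j)$ over pairs in an $r$-cube is at most $C_dr^{d+2}$. Hence

$$\operatorname{tr}\Pi\mathcal G\Pi\le nC_dN\ell^dr^{2-d}.$$

Take $t=\beta/(2C_d\ell^2)$. Linearizing the square with a Gaussian integral and applying Eq. (4), we find

$$\bar\mu\big(e^{t\|\Pi S\|^2/2}\big)\le\det(1-t\Pi\mathcal G\Pi/\beta)^{-1/2}\le e^{t\operatorname{tr}(\Pi\mathcal G\Pi)/\beta}.$$

Since $d\ge3$, we may fix $r$ so that the last exponent is at most $tN\ell^d\eta^2/64$. Then $E_2$ occurs in all $N$ cubes with probability at most $e^{-cN\ell^{d-2}}$. This event is rotation invariant, so the bound holds under $\mu^0$ too.

Finally, at least $3^{-d}|\mathcal A|$ cells of $\mathcal A$ have disjoint cubes $B$. If all are incorrect, one of the two events occurs in at least half of these cubes. A union bound completes the proof. ∎

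Now set $\gamma=\ell^{-d^2}$ and $L=A\ell$, with $A$ an integer. A *block* is a grid cube of side $L$. It has label $k$ if at least a fraction $1-\gamma$ of its cells have label $k$. It is correct if it and all its $*$-neighbors have one common label. Let $I_\Gamma$ be the event that all blocks in the set $\Gamma$ are incorrect.

**Lemma 5.** *For large $\ell$ as in Lemma 4, and all $A$ and finite $\Gamma$,*

$$\mu^0(I_\Gamma)\le\exp(-c_d\,\ell\,\gamma L^{d-1}|\Gamma|).\tag{6}$$

*Proof.* Let $B$ be the cube formed by a block and its $*$-neighbors. Let $\mathcal C$ run over the $*$-components, within $B$, of the incorrect cells. For each $\mathcal C$, discard $\mathcal C$ and all components of $B\setminus\mathcal C$ which fill at most half of $B$. By (G3), this discards at most $C_d\sum|\mathcal C|^\alpha$ cells.

No single $\mathcal C$ separates two remaining cells. By (G1) they are joined by a path of correct cells, so they share a label. If the central block is incorrect, every label is absent from more than $\gamma A^d$ cells of $B$. In that case

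$$\sum|\mathcal C|^\alpha\ge u^\alpha,\qquad u=(\gamma A^d/C_d)^{1/\alpha}=c_d\,\ell\,\gamma L^{d-1}.$$

With $f(s)=\min(s,s^\alpha u^{1-\alpha})$, this implies $\sum f(|\mathcal C|)\ge u$.

Take $N$ disjoint cubes $B$, and expand $\prod_{\mathcal C}[1+(e^{f(|\mathcal C|)}-1)]$ over all their components. At most $C_d^s$ $*$-connected sets of size $s$ contain a given cell. Lemma 4 therefore gives

$$\log\mu^0\big(e^{\sum f(|\mathcal C|)}\big)\le N(3A)^d\sum_{s\ge1}s^\alpha u^{1-\alpha}(C_d\,e\,y)^s\le C_d'\,Nu\,y/\gamma .$$

For large $\ell$ this is at most $Nu/2$. So all $N$ central blocks are incorrect with probability at most $e^{-Nu/2}$. We can take $N\ge3^{-d}|\Gamma|$. ∎

We now fix $\ell$, requiring also that $\gamma\le\eta$ and that the constant in Eq. (6) satisfy

$$c_d\,\ell\ge1+8d\beta\,5^{d+1}.\tag{7}$$

Take $K$ from Lemma 3. From here on $L$ is a multiple of $K$.

**Lemma 6.** *For all large $L$ the following holds. Let $U$ be a finite union of blocks, and let $\nu$ be a law on $U$ under which every block has label $0$. If $H(\nu|\pi_U)\le|U|/\sqrt L$, then*

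$$W(\nu,\mu^0|_U)\le5\gamma|U|.$$

*Proof.* Suppose this fails along a sequence with $L\to\infty$. Tile $U$ by cubes $q$ of side $K$, and let $\rho=\bigotimes_q\mu^0|_q$. Given all the walls, both $\mu^0|_U$ and $\pi_U$ equal $\bigotimes_q\mu_q^\sigma$. Lemma 3 thus gives $W(\mu^0|_U,\rho)\le\gamma|U|$. Applying Eq. (3) conditionally on the walls gives

$$W(\nu,\rho)\le o(|U|)+\sum_q\nu(D_q).$$

By Lemma 2, along a subsequence the law seen from a uniformly chosen $q$ converges to some $\sum_ka_k\mu^k$. The mean fraction of cells with label $0$ is at least $1-\gamma$. In the limit it is at most $a_0+(1-a_0)/4$, so $1-a_0\le2\gamma$.

Since $D_q\le K^d$, the limiting mean of $D_q$ is at most $3\gamma K^d$. Therefore $W(\nu,\mu^0|_U)\le(4\gamma+o(1))|U|$, a contradiction. ∎

## IV. RESULTS FOR THE RANDOM MODEL

### A. Contours

Switch on the disorder, and the change of temperature, in a finite set $\Lambda$. For $|\beta'-\beta|\le1$ define

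$$w=\prod_{i\in\Lambda}np_i(\sigma_i)\prod_{\langle ij\rangle\subset\Lambda}e^{(\beta'-\beta)S_i\cdot S_j},\qquad Z(p)=\mu^0(w),\qquad P=\frac{w\,\mu^0}{Z(p)}.$$

As a function of one $p_i$, any partition function of this kind has the form $\sum_lp_i(l)z_l$, with $z_l/z_{l'}\le e^{4d(\beta+1)}$. Put $C_0=n+2d+e^{4d(\beta+1)}$. Replacing $p_i$ by $p_i'$ then changes the logarithm of the partition function by at most $C_0(t_i+t_i')$.

For a finite set $D$ write $w=w_Dw_{\rm out}$, where $w_D$ contains the factors involving sites of $D$. Using also $np_i\le1+nt_i$, we obtain

$$w_D\le e^{b(D)},\qquad\mu^0(w_D\mid\sigma_{D^c})\ge e^{-b(D)},\qquad b(D)=C_0\sum_{i\in D}(t_i+|\beta'-\beta|).\tag{8}$$

A *contour* is a finite $*$-component $\Gamma$ of the incorrect blocks. It *encloses* every block outside the infinite component of its complement.

Let $V$ be a component of that complement. By (G2), the blocks of $V$ at maximum-norm distance one from $\Gamma$ share a label. These blocks are correct, so the blocks of $V$ at distance two have the same label. Define a function $k$ on blocks to equal this label throughout $V$, and to equal $0$ on $\Gamma$. For $k$ vanishing on the infinite component, let $E(\Gamma,k)$ be the event that $\Gamma$ is a contour with these labels.

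At most $C_d^s$ possible contours of size $s$ enclose a given block. By Eq. (6), for large $L$, it holds $\mu^0$-almost surely that all $*$-components of incorrect blocks are finite and that each block is enclosed by finitely many of them.

By (G1), the unenclosed blocks are joined by paths of correct blocks, so they share a label. By ergodicity this label is deterministic. It is $0$, because a block is unenclosed with probability close to one, whereas a cell has a nonzero label with probability at most $1/4$. The outer neighbors of an outermost contour are unenclosed. Since $P\ll\mu^0$, we conclude that $P$-almost surely

$$Q\text{ does not have label }0\ \Longrightarrow\ E(\Gamma,k)\text{ occurs for some }(\Gamma,k)\text{ enclosing }Q.\tag{9}$$

For any finitely supported $Z_n$-valued function $k$ on blocks, define the rotation $\Theta=\Theta_k$ by

$$(\Theta\sigma)_i=\sigma_i-k(i),\qquad(\Theta p)_i(l)=p_i(l+k(i)).$$

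Put $F(k)=\log Z(\Theta_kp)$. Let $b_\Gamma$ be the value of $b$ on the union of the blocks within distance two of $\Gamma$.

**Lemma 7.** *For all large $L$, uniformly in $\Lambda,p,\beta',\Gamma$ and $k$,*

$$P(E(\Gamma,k))\le\exp\big(-\gamma L^{d-1}|\Gamma|+2b_\Gamma+|F(k)-F(0)|\big).\tag{10}$$

*Proof.* Write $s=|\Gamma|$ and $E=E(\Gamma,k)$. We may assume that $-\log P(E)+2b_\Gamma\le L^{d-1}s$, since otherwise Eq. (10) is immediate. Let $\nu=P(\cdot\mid E)$.

*Choosing the cut.* Let $U$ be the union of the blocks at distance exactly two from $\Gamma$. Under $\Theta\nu$, all these blocks have label $0$. The measure $\pi_U$ is invariant under $\Theta$, because no bond joins different components of the complement of $\Gamma$. By Eq. (8), the density of $P|_U$ with respect to $\pi_U$ is at most $\exp(2b_\Gamma+C|U|/L)$. Thus

$$H(\Theta\nu|_U\,|\,\pi_U)\le L^{d-1}s+C|U|/L.$$

If $|U|\ge\gamma L^ds$, this is at most $|U|/\sqrt L$ for large $L$, and Lemma 6 applies. If $|U|<\gamma L^ds$, we use the trivial bound $W\le|U|$. Since $|U|\le5^dL^ds$, in both cases

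$$W(\nu|_U,\Theta^{-1}\mu^0|_U)\le5^{d+1}\gamma L^ds.$$

Let $\Gamma^+$ be the union of the blocks within distance one of $\Gamma$. For $0\le j<L$, consider the set of sites within maximum-norm distance $j$ of $\Gamma^+$. These $L$ sets have disjoint exterior boundaries, all contained in $U$. One of the sets, call it $D$, therefore satisfies

$$W(\nu|_{\partial D},\Theta^{-1}\mu^0|_{\partial D})\le5^{d+1}\gamma L^{d-1}s.\tag{11}$$

For spins $\tau$ on $\partial D$, let $z(\tau)$ be the pure partition function in $D$. Let $z_\Gamma(\tau)$ be its restriction to $I_\Gamma$, an event which depends only on the spins in $\Gamma^+$. Define

$$\Psi(\tau)=\log z_\Gamma(\tau)-\log z(\Theta\tau).$$

Changing one spin of $\tau$ changes $\Psi$ by at most $8d\beta$.

On configurations outside $D$, define the measure $\lambda=\mu^0|_{D^c}/z(\tau)$. It is invariant under $\Theta$. This follows from the Gibbs property in a box containing $D$ and the support of $k$, since $\Theta$ preserves the energy of every bond outside $D$.

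*The pure system.* The invariance of $\lambda$ gives

$$(\Theta^{-1}\mu^0)(e^\Psi)=\int z_\Gamma(\Theta^{-1}\tau)\,d\lambda=\int z_\Gamma(\tau)\,d\lambda=\mu^0(I_\Gamma).$$

By Jensen's inequality and Eqs. (6), (7) and (11),

$$\nu(\Psi)\le\log\mu^0(I_\Gamma)+8d\beta\,5^{d+1}\gamma L^{d-1}s\le-\gamma L^{d-1}s.\tag{12}$$

*The random system.* Since $E\subset I_\Gamma$, Eq. (8) gives the inequality of measures

$$Z(p)P(E)\,\nu|_{D^c}\le e^{b_\Gamma}w_{\rm out}\,z_\Gamma\,\lambda.$$

The factor $w_{\rm out}$ is unchanged when $\sigma$ and $p$ are rotated together. The lower bound in Eq. (8) and the invariance of $\lambda$ therefore give

$$Z(\Theta p)\ge e^{-b_\Gamma}\int w_{\rm out}\,z(\Theta\tau)\,d\lambda\ge e^{-2b_\Gamma}Z(p)P(E)\,\nu(e^{-\Psi}).$$

Jensen's inequality and Eq. (12) now yield Eq. (10). ∎

### B. Fluctuations of the disorder

The next estimate adapts the argument of Refs. 5 and 16 to rotations by several different angles.

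**Lemma 8.** *Fix $L$. There is $\delta_0>0$ such that the following holds for every $\Lambda$ and every block $Q$, whenever $\delta\le\delta_0$ and $|\beta'-\beta|\le\delta_0$. With probability at least $1-\eta$, all pairs $(\Gamma,k)$ enclosing $Q$ satisfy*

$$2b_\Gamma\le|\Gamma|,\qquad|F(k)-F(0)|\le|\Gamma|.$$

*Proof.* Let $s=|\Gamma|$. The quantity $b_\Gamma$ is a sum of at most $5^ds$ independent, bounded, nonnegative block variables, whose means tend to zero with $\delta_0$. For any fixed $a$ and small enough $\delta_0$, we therefore have $\Pr(2b_\Gamma>s)\le2^se^{-as}$. Taking $a$ large and summing over $\Gamma$, the first bound fails with probability at most $\eta/2$.

*Increments.* Let $k,k'$ differ on $v$ blocks, and condition on the disorder outside these blocks. By rotation invariance, $F(k)$ and $F(k')$ have the same conditional mean.

Reveal the remaining $p_i$ one at a time. For either function, each martingale increment $\Delta_i$ satisfies $|\Delta_i|\le C_0(t_i+\delta)$. Its conditional exponential moment thus obeys

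$$\mathbb E\,e^{a\Delta_i}\le\min\big(e^{2C_0|a|},\ 1+2C_0^2\delta a^2e^{2C_0|a|}\big)\le e^{\kappa_0a^2}$$

for all real $a$, where $\kappa_0\to0$ as $\delta\to0$. Consequently

$$\Pr(|F(k)-F(k')|>a)\le4e^{-a^2/(\kappa v)},\tag{13}$$

where $\kappa\to0$ as $\delta\to0$ at fixed $L$.

*Approximations.* A function $k$ belonging to a contour of size $s$ has at most $2ds$ neighboring pairs with different values. Each such pair contains a block of $\Gamma$. Define $k^{(j)}$ to be constant on each grid cube of $2^j$ blocks per side, and equal there to the most frequent value of $k$. Ties are broken by a fixed rule.

By (G3), $k^{(j)}$ differs from $k$ on at most $C2^js$ blocks. If two adjacent cubes receive different values, (G3) shows that their union contains at least $c2^{j(d-1)}$ discordant pairs of $k$. So the number of discordant pairs of cubes is at most

$$N_j=\lfloor Cs2^{-j(d-1)}\rfloor .$$

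In particular $k^{(j)}\equiv0$ once $N_j=0$.

The discordant pairs of cubes, with their values, determine $k^{(j)}$. Mark a block of $\Gamma$ in each pair. Order the marks along a walk of length at most $Cs$ which starts at $Q$ and visits all of $\Gamma$. The successive displacements have total length at most $Cs$. Hence the number of possible $k^{(j)}$, over all contours of size $s$ enclosing $Q$, is at most

$$C^{N_j}\binom{\lceil Cs\rceil+dN_j}{dN_j}\le\exp\big(C(j+1)s2^{-j(d-1)}\big).$$

*Summing over scales.* By Eq. (13), the probability that some $|F(k^{(j)})-F(k^{(j+1)})|$ exceeds $s/[2(j+1)^2]$ is at most

$$4\exp\Big(C(j+1)s2^{-j(d-1)}-\frac{cs}{\kappa2^j(j+1)^4}\Big).$$

Since $d\ge3$, for small $\kappa$ the first term in the exponent is at most half the second, for every $j$. Only scales with $N_j\ge1$ contribute, and these have $2^j\le C\sqrt s$. The bound is then at most $4\exp(-cs^{1/4}/\kappa)$. Its sum over these $j$ and all $s$ is less than $\eta/2$ for small $\kappa$. Outside this event the increments add up to less than $s$. ∎

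### C. Proof of the theorem

At most $C^s$ pairs $(\Gamma,k)$ of size $s$ enclose a given block. Fix $L$ large enough for Eq. (9) and Lemma 7, and so that

$$\sum_{s\ge1}C^se^{-(\gamma L^{d-1}-2)s}\le\eta.$$

Take $\delta_0$ from Lemma 8. By Eqs. (9) and (10), the disorder-averaged probability that a block $Q$ does not have label $0$ is at most $2\eta$. Its mean spin $\bar S_Q$ therefore satisfies

$$\mathbb E\,P\big(|\bar S_Q-m_0|\big)\le\eta+2\gamma+4\eta\le7\eta,\tag{14}$$

uniformly in $Q$ and $\Lambda$.

Take a subsequential limit of the joint law of $(p,\sigma)$ as $\Lambda\uparrow\mathbb Z^d$. Average it over translations and take a further limit. The result is translation invariant and has the prescribed law for $p$. The Gibbs kernels are continuous in $(p,\sigma)$, so the conditional law of $\sigma$ given $p$ is almost surely a Gibbs state of Eq. (2) at $\beta'$.

By the ergodic theorem $M$ exists almost surely, and Eq. (14) gives $\mathbb E|M-m_0|\le7\eta$. The event $|M-m_0|\le8\eta$ thus has positive probability. Its conditional probability given $p$ is translation invariant, so it is almost surely a positive constant. This is a tail event for the spins, and conditioning on it yields a Gibbs state.

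This proves the theorem for $k=0$. A global rotation of the spins and fields gives the other values of $k$. ∎

## V. DISCUSSION

For Eq. (1) with even $n$, let $T_M(x)$ be the supremum of the temperatures at which a magnetized Gibbs state exists. Points of differentiability accumulate at $T_c$, so the theorem gives

$$\liminf_{x\to0}T_M(x)\ge T_c,$$

uniformly in $G\in[0,\infty]$. This statement needs no assumption about latent heat.

On the simple cubic lattice the infrared bound[10] gives $T_c\ge J/[2\mathcal G(0,0)]>1.97J$ for every clock model. Ref. 3 suggested that the ferromagnetic region shrinks in both $T$ and $x$ as $n$ grows. We find that its extent in $T$ near $x=0$ exceeds $1.97J$ for every even $n$. Its width in $x$ is still expected to vanish as $n\to\infty$.

The theorem also restricts the location of a QLRO phase. Every point $(T,0)$ with $0<T<T_c$ and no latent heat has a neighborhood in the $(T,x)$ plane which is ferromagnetic. The closure of an unmagnetized phase can therefore meet this part of the axis only at first-order transitions of the pure model. No such transitions are expected below $T_c$, although we have not excluded them.

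The proof uses compactness and gives no numerical value for $\delta_0$. It does not decide whether QLRO exists at $x=1/16$. Even $n$ is needed only in Lemma 3, so a proof of that lemma for odd $n\ge5$ would extend the theorem to all clock models.

## VI. CONCLUSION

We have proved that the ferromagnetic phase of the even-$n$ clock models and of all Potts models survives dilute or weak random fields in three or more dimensions. This holds at all but at most countably many temperatures below the pure critical point. For the $Z_6$ model, and the commensurate charge-density wave which it describes, a small enough concentration of infinitely strong pins leaves six ordered states, with an order parameter as close as desired to its pure value.
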